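\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\renewcommand\P{\mathbf P}
\newcommand\E{\mathbf E}
\newcommand\HH{\mathbf H}
\newcommand\al{\alpha}
\newcommand\la{\lambda}
\newcommand\eps{\varepsilon}
\newcommand\Pf{\operatorname{Pf}}
\newcommand\cok{\mathbf{Cok}}
\newcommand\covol{\operatorname{covol}}
\newcommand\tors{{\operatorname{tors}}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}
\title{Square-free Pfaffians and determinants of sparse random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cokernel of a large random skew-symmetric integral matrix of even size has cube-free order with a universal limiting probability, about $.5590$. This answers the skew-symmetric case of a question of Nguyen and Wood. The entries may be polynomially large, or non-zero with probability only $n^{-1/8}$. In the same range we find the probability that an i.i.d.\ matrix has square-free determinant. The main tool is an entropy inequality, which shows that these Pfaffians and determinants avoid every sufficiently thin set of integers.
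\end{abstract}
\maketitle

\section{Introduction}

If $A$ is a non-singular skew-symmetric integral matrix of size $n$, then $\cok(A)=\Z^n/A\Z^n$ is a finite group of order $\Pf(A)^2$ with a perfect alternating pairing. Random groups of this form are the standard model for Tate--Shafarevich groups of elliptic curves \cite{BKLPR,Del,PPVW}. Nguyen and Wood \cite{NW} showed that their Sylow subgroups have a universal law. They also obtained a \emph{global} statistic, involving all primes at once: the probability that $\cok(A)$ is the square of a cyclic group.

Their paper ends by asking for the probability of square-free order, which in the skew-symmetric case becomes cube-free order. This is a different kind of problem. A prime that violates cyclicity already divides minors of smaller submatrices, so it can be put on a short list and followed as the matrix is exposed. A prime with $p^2\mid\Pf(A)$ typically first appears with the last row. It may be as large as $n^{cn}$, while a row of bounded entries has only $e^{O(n)}$ possible values.

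Here we answer the question for skew-symmetric matrices, including polynomially sparse ones. Fix $T\ge1$, and let $n^{-1/8}\le\al=\al_n\le1/2$. We call a random integer $\xi=\xi_n$ \emph{admissible} if $|\xi|\le n^T$, if
\begin{equation}\label{bal}
\P(\xi\equiv a \bmod p)\le1-\al\quad\text{for all primes $p$ and all $a$},
\end{equation}
and if for some integer $1\le d\le T$
\begin{equation}\label{shift}
\sum_{a\in\Z}\min\{\P(\xi=a),\P(\xi=a+d)\}\ge\al .
\end{equation}
Examples are any fixed bounded $\xi$ that is non-constant modulo every prime, Bernoulli variables of mean between $n^{-1/8}$ and $1/2$, and uniform integers in $[-X,X]$ with $1\le X\le n^T$.

\begin{theorem}\label{thm:alt}
Let $A_n$ be skew-symmetric, with entries above the diagonal that are i.i.d.\ copies of an admissible $\xi$. As $n\to\infty$ through even integers,
$$\P\big(|\cok(A_n)|\text{ is cube-free}\big)=\P\big(\Pf(A_n)\text{ is square-free}\big)\longrightarrow
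\prod_{p}\Big(1-\frac1{p^2+p}\Big)\prod_{i=1}^\infty\zeta(2i+1)^{-1}\approx .5590 .$$
\end{theorem}

A determinant is the Pfaffian of a bipartite matrix, and our proof covers that case too.

\begin{theorem}\label{thm:iid}
Let $Q_n$ be an $n\times n$ matrix of i.i.d.\ copies of an admissible $\xi$. Then
$$\lim_{n\to\infty}\P\big(\det(Q_n)\text{ is square-free}\big)=\prod_{k=2}^\infty\zeta(k)^{-1}\approx .4358 .$$
\end{theorem}

Both theorems rest on a result that does not mention primes. Put
$$\Delta=\al^{-5/2}n^{1/2}\log^5n .$$

\begin{theorem}\label{thm:thin}
Let $\mathcal E_n\subset\Z\setminus\{0\}$ satisfy $|\mathcal E_n\cap[-x,x]|\le e^{-y_n}x$ for all $x>0$, where $y_n/\Delta\to\infty$. Then $\P(\Pf(A_n)\in\mathcal E_n)\to0$ and $\P(\det(Q_n)\in\mathcal E_n)\to0$.
\end{theorem}

For fixed $\al$ this applies to every set whose density is at most $\exp(-n^{1/2+\eps})$ at all scales.

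\begin{center}{\bf Earlier work and the method of this paper}\end{center}

\subsection{Skew-symmetric matrices}
The local law was proposed by Delaunay \cite{Del}, proved for Haar matrices in \cite{BKLPR}, and shown to be universal in \cite[Theorem 1.13]{NW}. Shen \cite{Shen} made this universality quantitative. Jung, Lee and Yu \cite{JLY} extended it to the sharp sparsity threshold, and raised the problem of global statistics for sparse matrices. These results do not exclude large square factors of the Pfaffian.

\subsection{Non-symmetric matrices}
Nguyen and Wood \cite{NW0} found the probability that $\cok(Q_n)$ is cyclic under \eqref{bal} with $\al\ge n^{-1+\eps}$. They conjectured that the local upper bound for the probability of a square-free determinant is attained. Theorem \ref{thm:iid} confirms this for admissible entries.\footnote{The constant displayed with the conjecture in the arXiv version of \cite{NW0} has an extra factor $\zeta(2)^{-1}$. The local law \cite[Proposition 2.1]{NW0} gives the constant stated here; see Section \ref{sec:deduce}.}

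\subsection{Fixed dimension}
When $n$ is fixed and the entries fill a growing box, square-free determinants were counted by Kovaleva \cite{Kov} and by Ostafe and Shparlinski \cite{OS}. Prime determinants and Pfaffians were counted by Kotsovolis and Woo \cite{KW}. These results do not apply to a fixed entry distribution in growing dimension.

\subsection{Proof methods}
As in \cite{NW0,NW}, we divide the primes into three ranges.
\begin{itemize}
\item (Small primes, Section \ref{sec:small}) We replace the rows by uniform ones, one at a time, in the Fourier coefficients of the Pfaffian.
\item (Moderate primes, Section \ref{sec:mod}) We bound these coefficients by those of a lazy i.i.d.\ determinant, in the manner of Hal\'asz \cite{Hal} and Kahn, Koml\'os and Szemer\'edi \cite{KKS}. The first factor of $p$ is then controlled by \cite{NW0}, and Kneser's theorem saves enough on the second.
\item (Large primes, Sections \ref{sec:lat}--\ref{sec:thin}) We show that a new column has almost maximal entropy in the cokernel of the matrix before it. A suitable weighted sum of random columns has this property by Fourier analysis. If a single column falls short, a sum-difference inequality forces a certain entropy to grow rapidly with the size of the matrix. Its possible range grows slowly, so the deficit stays small.
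\end{itemize}
The last argument is the new one. It draws on the sum-difference method of Katz and Tao \cite{KT}, in the entropy form of Ruzsa \cite{Ruz} and Tao \cite{Tao}, and on Bukh's binary treatment of dilates \cite{Bukh}. It also uses the familiar device of reducing mutual information by conditioning on extra samples (see for instance \cite{RT}). The passage between alternating matrices and isotropic lattices is in the spirit of \cite{BKLPR}.

\subsection{Notations}
We write $L=\log n$ and $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$. The constants $C,c>0$ depend only on $T$ and may change from line to line. We always take $n$ large. Shannon entropy is $\HH$, and $\Lambda^*=\operatorname{Hom}(\Lambda,\Z)$. We will use
\begin{equation}\label{room}
\Delta\le n^{-1/16}L^5\cdot\al n .
\end{equation}

We often use \emph{Odlyzko's bound} \cite{Odl}. If a vector over a field has independent coordinates, each with all atoms at most $1-\al$, then it lies in a given subspace of codimension $j$ with probability at most $(1-\al)^j$.

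By \eqref{shift} there is a probability measure $\nu$ such that the law of $\xi$ dominates both $\al\nu$ and its translate by $d$. Hence
\begin{equation}\label{psi}
|\E e(\theta\xi)|\le1-\al+\al|\cos\pi d\theta|\le\psi_\al(d\theta),\qquad
\psi_\al(\theta):=1-\tfrac\al2\sin^2\pi\theta\le e^{-2\al\|\theta\|^2}.
\end{equation}

\subsection{The two models}
From now on $n$ is even and $A_n=(x_{ij})$ is skew-symmetric, of one of two kinds.
\begin{itemize}
\item \emph{Model I} ($s=1$) is the matrix of Theorem \ref{thm:alt}.
\item In \emph{Model II} ($s=2$), we have $x_{ij}=0$ when $i\equiv j\bmod2$, and the $x_{ij}$ with $i$ odd and $j$ even are i.i.d.\ copies of $\xi$. Thus $\Pf(A_n)=\pm\det(Q_{n/2})$.
\end{itemize}
In Model II the odd indices and the even indices form two \emph{sides}. In Model I there is one side. Let $A_m$ be the upper left $m\times m$ corner, and let $X_m=(x_{im})_{i<m}$. Expansion in the last column gives
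\begin{equation}\label{expand}
\Pf(A_n)=X_n\cdot\mathbf b,\qquad A_{n-1}\mathbf b=0,
\end{equation}
where $\mathbf b$ consists of the signed principal Pfaffians of size $n-2$ of $A_{n-1}$. We write $g$ for the greatest common divisor of its coordinates.

\section{The global statistics from the main inputs}\label{sec:deduce}

Besides Theorem \ref{thm:thin}, we need two inputs.

\begin{prop}\label{prop:small}
In Model I, the valuations of $\Pf(A_n)$ at any fixed finite set of primes converge jointly in law to independent finite random variables $V_p$, with
$$\P(V_p\le1)=\Big(1-\frac1{p^2+p}\Big)\prod_{i\ge1}(1-p^{-2i-1}).$$
\end{prop}

\begin{prop}\label{prop:mod}
In both models, for every prime $p>T$,
$$\P(p^2\mid\Pf(A_n))+\P(p\mid g)\le C\Big(\frac1{p^2}+\frac1{pL^2}+e^{-c\al n/L^4}\Big).$$
Moreover $\P(\Pf(A_m)=0)\le Ce^{-c\al n}$ for even $m\in[n/2,n]$.
\end{prop}

Set $P=\exp(\Delta L^2)$. We have $\sum_{p\le P}1/p\le CL$, so \eqref{room} and Proposition \ref{prop:mod} give, for fixed $k>T$,
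\begin{equation}\label{middle}
\P\big(p^2\mid\Pf(A_n)\text{ or }p\mid g\text{ for some prime }k<p\le P\big)\le C/k+o(1).
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:alt} and \ref{thm:iid}]
At most $3x/P$ non-zero integers in $[-x,x]$ are divisible by $p^2$ for some $p>P$. By Theorem \ref{thm:thin}, $\Pf(A_n)$ is one of these with probability $o(1)$. By \eqref{middle}, the probability that $\Pf(A_n)$ is square-free is therefore within $C/k+o(1)$ of the probability that $p^2\nmid\Pf(A_n)$ for all $p\le k$.

In Model I the latter probability is given by Proposition \ref{prop:small}. In Model II, by \cite[Proposition 2.1]{NW0}, the Sylow subgroups of $\cok(Q_{n/2})$ at $p\le k$ are asymptotically independent, and a $p$-group $B$ has limiting probability $|\operatorname{Aut}B|^{-1}\prod_{i\ge1}(1-p^{-i})$. The local factor is thus
$$\Big(1+\frac1{p-1}\Big)\prod_{i\ge1}(1-p^{-i})=\prod_{i\ge2}(1-p^{-i}).$$
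Let $n\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Treatment for small primes: replacement of rows}\label{sec:small}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Fix an integer $q\ge2$ and $\theta\in q^{-1}\Z$. For $j=1,\dots,n$ in turn, replace the off-diagonal entries in row and column $j$ by uniform residues modulo $q$. We claim that each step changes $\E e(\theta\Pf)$ by $o(1/n)$.

At step $j$, condition on the matrix $A'$ obtained by deleting row and column $j$. As in \eqref{expand}, the Pfaffian is a linear form in row $j$ whose coefficient vector $\mathbf b'$ satisfies $A'\mathbf b'=0$. If $\theta\mathbf b'\equiv0\bmod1$, both conditional expectations equal $1$. If $\theta\mathbf b'$ has at least $\sqrt n$ non-integral coordinates, then by \eqref{bal} both have modulus at most $\exp(-c_q\al\sqrt n)$, with $c_q>0$ depending on $q$.

In the remaining case, a multiple of $\theta\mathbf b'$ gives a non-zero kernel vector of $A'$ modulo some prime $p\mid q$, with support smaller than $\sqrt n$. For a fixed such vector, the rows outside its support impose independent conditions. So this case has probability at most $q(nq)^{\sqrt n+1}(1-\al)^{n/2}=o(1/n)$. This proves the claim.

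Thus $\Pf(A_n)\bmod q$ has asymptotically the same law as for uniform entries. For uniform entries, different primes are independent. By \cite[Theorem 3.9]{BKLPR}, the cokernel of a Haar skew-symmetric matrix of even size over $\Z_p$ converges in law to a finite group. Each group $B$ of the form $H\times H$ has probability $|B|\,|\operatorname{Sp}(B)|^{-1}\prod_{i\ge0}(1-p^{-2i-1})$. The groups with $V_p\le1$ are $0$ and $(\Z/p\Z)^2$, and
$$(1-p^{-1})\Big(1+\frac p{p^2-1}\Big)=1-\frac1{p^2+p}.\qedhere$$
\end{proof}

\section{Treatment for moderate primes: comparison with lazy determinants}\label{sec:mod}

For $0<\beta\le1/2$, let $\eta_\beta$ equal each of $\pm1$ with probability $\beta/8$, and $0$ otherwise. Its characteristic function is $\psi_\beta>0$. Let $D_\beta$ be the determinant of an $N\times N$ matrix of i.i.d.\ copies of $\eta_\beta$, and put $F(\theta)=\E e(\theta D_\al)$.

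We quote \cite[Proposition 2.2]{NW0} with $u=0,1$. For $\beta\ge N^{-1/2}$ and every prime $p$,
\begin{equation}\label{NWrank}
\P(p\mid D_\beta)\le2p^{-1}+Ce^{-c\beta N},
\end{equation}
and an $(N-1)\times N$ matrix with such entries fails to have full rank modulo $p$ with probability at most $2p^{-2}+Ce^{-c\beta N}$.

\begin{lemma}\label{lem:dom}
For $2N\le n$ and $\theta\in\R$ we have $|\E e(\theta\Pf(A_{2N}))|\le F(d^N\theta)$. If $2N=n$, then also $\P(\theta g\in\Z)\le F(d^N\theta)$.
\end{lemma}

\begin{proof}
Take the even indices $j$ one at a time, starting with $2N$. Given the entries outside row and column $j$, the Pfaffian is a linear form $\sum_ix_{ij}b_i$. By \eqref{psi}, the conditional expectation of $e(\theta\Pf)$ has modulus at most $\prod_{i\text{ odd}}\psi_\al(d\theta b_i)$.

This product is exactly the conditional expectation obtained after replacing $x_{ij}$ by a copy of $d\eta_\al$ for odd $i$, and by $0$ for even $i$. So each replacement increases $|\E e(\theta\Pf)|$. At the end the Pfaffian is $\pm d^ND_\al$, which gives the first claim. For the second, note that the product at the first step equals $1$ whenever $\theta g\in\Z$.
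\end{proof}

\begin{lemma}\label{lem:support}
Let $N=n/2$. There is an absolute $\delta>0$ such that, for each prime $p$, the following holds with probability at least $1-Ce^{-c\al n}$. An $(N-1)\times N$ matrix of i.i.d.\ copies of $\eta_\al$ has no non-zero kernel vector modulo $p$ with support at most $\delta N$.
\end{lemma}

\begin{proof}
Fix a vector of support $j$, and let $j'=\min(j,\lfloor1/\al\rfloor)$. Consider the part of its product with a random row that comes from $j'$ coordinates of the support. It is zero with probability at least $3/4$. It is non-zero with probability at least $3\al j'/16$, as one sees by making exactly one entry non-zero. So the whole product vanishes with probability at most $\exp(-c\min(1,\al j))$.

A kernel vector of minimal support $j$ is determined up to scaling by its support and $j-1$ of the rows. The probability in question is therefore at most
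$$\sum_{j\le\delta N}\binom Nj^2\exp\big(-c\min(1,\al j)(N-j)\big)\le Ce^{-c\al n}$$
when $\delta$ is small.
\end{proof}

\begin{lemma}\label{lem:kneser}
Let $q\in\{p,p^2\}$, let $J\ge1$ be an integer, and put $\beta=\al/(5J^2)$. If $v\in\Z^N$ has at least $\delta N$ coordinates prime to $p$, then
$$\frac1q\sum_{0\ne a\bmod q}\prod_i\psi_\al(av_i/q)\le\frac1J\,\P(p\mid\boldsymbol\eta\cdot v)+e^{-\al\delta N/(10J^2)},$$
where $\boldsymbol\eta$ consists of i.i.d.\ copies of $\eta_\beta$.
\end{lemma}

\begin{proof}
Let $f(a)=\sum_i\|av_i/q\|^2$ and $S_x=\{a\in\Z/q\Z:f(a)\le x\}$. Since $\sqrt f$ is subadditive, the $J$-fold sumset of $S_x$ lies in $S_{J^2x}$.

The average of $f$ over the subgroup of order $p$ is at least $\delta N/20$. So for $x<x_0:=\delta N/(20J^2)$, the sumset contains $0$ but no non-trivial subgroup. Its stabilizer is then trivial, and Kneser's theorem \cite[Chapter 5]{TV} gives $J(|S_x|-1)\le|S_{J^2x}|$. Hence
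$$\sum_{a\ne0}e^{-2\al f(a)}=\int_0^\infty2\al e^{-2\al x}(|S_x|-1)\,dx\le\frac1J\sum_ae^{-2\al f(a)/J^2}+qe^{-2\al x_0}.$$
As $\psi_\beta(\theta)\ge e^{-10\beta\|\theta\|^2}$, the last sum is at most $\sum_a\prod_i\psi_\beta(av_i/q)=q\,\P(q\mid\boldsymbol\eta\cdot v)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mod}]
Since $p>T$, the integer $d$ is a unit modulo $p$. By Lemma \ref{lem:dom} and Fourier inversion, $\P(p\mid\Pf(A_m))\le\P(p\mid D_\al)$ with $N=m/2$. Letting $p\to\infty$ in \eqref{NWrank} gives the last assertion.

Now take $N=n/2$, and put $Z_q=q^{-1}\sum_{a\ne0}F(a/q)$. Lemma \ref{lem:dom} gives
$$\P(p^2\mid\Pf(A_n))\le p^{-2}+Z_{p^2},\qquad\P(p\mid g)\le2Z_p .$$
Let $v$ be the vector of cofactors of the last row of the matrix defining $D_\al$, so that $F(\theta)=\E\prod_i\psi_\al(\theta v_i)$. By the quoted rank bound and Lemma \ref{lem:support}, $v$ satisfies the hypothesis of Lemma \ref{lem:kneser} except with probability $2p^{-2}+Ce^{-c\al n}$. With $J=\lceil L^2\rceil$ we obtain
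$$Z_q\le2p^{-2}+J^{-1}\P(p\mid\boldsymbol\eta\cdot v)+Ce^{-c\al n/L^4}.$$
Finally, $0<\psi_\al\le\psi_\beta$. So replacing the other rows by $\eta_\beta$-rows, one at a time, increases every Fourier coefficient of the determinant $\boldsymbol\eta\cdot v$. Thus $\P(p\mid\boldsymbol\eta\cdot v)\le\P(p\mid D_\beta)$, and \eqref{NWrank} completes the proof.
\end{proof}

\section{Treatment for large primes: kernel lattices}\label{sec:lat}

We need a description of $\cok(A_m)$ that reveals little else about $A_m$. We obtain one by adjoining a few auxiliary columns.

Let $r_0=\lceil C_0L/\al\rceil$ and $r=400r_0$, where $C_0$ is a large constant. Let $U$ be an $n\times r$ matrix independent of $A_n$. Each side has $r/s$ of its columns, and these have independent uniform $\{0,1\}$ entries on that side and zeros elsewhere. Let $U_m$ consist of the first $m$ rows of $U$, and put $N_m=[A_m\mid U_m]$. We call $m$ \emph{regular} if
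\begin{equation}\label{regular}
N_m\Z^{m+r}=\Z^m\qquad\text{and}\qquad|N_m^{\mathsf T}y|\ge|y|/(3n)\quad\text{for all }y\in\R^m .
\end{equation}

\begin{lemma}\label{lem:reg}
With probability at least $1-n^{-10}$, every $m\le n$ is regular, and every $A_m$ has corank at most $r_0$ over $\Q$ and over every $\F_p$.
\end{lemma}

\begin{proof}
\emph{Coranks.} This is the watch list argument of \cite{NW0}. Over any field, the corank increases by one from $A_m$ to $A_{m+1}$ if $X_{m+1}$ lies in the column space of $A_m$. Otherwise it decreases by one. If the corank is $j$, the column space has codimension at least $(j-1)/2$ on each side. So an increase has probability at most $(1-\al)^{(j-1)/2}$.

For large $C_0$, the corank over $\Q$ therefore stays below $r_0$ except with probability $n^{-20}$. While this holds, any prime at which $A_m$ has corank $r_0$ divides a fixed non-zero minor of $A_m$. By Hadamard's bound there are at most $CnL$ such primes. A union bound over them and over $m$ shows that no corank increases from $r_0$, except with probability $n^{-20}$.

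\emph{Surjectivity.} Condition on $A_m$, with coranks as above, and fix a field and a side. Each column of $U_m$ on that side leaves a given proper subspace with probability at least $1/2$. So $r/4$ of them complete the column space on that side, except with probability $n^{-20}$. Use half of the columns to do this over $\Q$. This produces a non-zero $m\times m$ minor. Use the other half for each of its at most $CnL$ prime factors.

\emph{The lower bound.} Consider row $i$ of $N_m$. In Model I, delete column $i$. In Model II, $N_m$ is block diagonal after permuting rows and columns, and we keep only the block containing row $i$. Row $i$ now has independent entries and is independent of the other rows. The orthogonal complement of the other rows has dimension $k\ge r/2$.

By choosing a $k\times k$ minor of largest modulus, we find a basis $v_1,\dots,v_k$ of this complement that has entries in $[-1,1]$ and restricts to the standard basis on some $k$ coordinates. Condition on the other coordinates of row $i$. Its products with the $v_j$ are then independent, and each has modulus below $1/2$ with probability at most $1-\al$. So, except with probability $(1-\al)^{r/2}\le n^{-20}$, row $i$ is at distance at least $1/(3\sqrt n)$ from the span of the other rows. If this holds for all $i$, then $|N_m^{\mathsf T}y|\ge\max_i|y_i|/(3\sqrt n)$, as required.
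\end{proof}

\subsection{The lattices}
For regular $m$, define
$$K_m=\{(w,z)\in\Z^m\times\Z^r:A_mw+U_mz=0\},\qquad\pi(w,z)=(z,U_m^{\mathsf T}w),\qquad\Lambda_m=\pi(K_m)\subset\Z^{2r}.$$
On $K_m\otimes\R$, skew-symmetry gives $N_m^{\mathsf T}w=(U_mz,U_m^{\mathsf T}w)$. By \eqref{regular}, it follows that $\pi$ changes lengths by a factor between $n^{-C}$ and $n^C$, and that $w$ is integral whenever $\pi(w,z)$ is. So $\Lambda_m$ is a primitive sublattice of rank $r$, isomorphic to $K_m$.

For $u\in\Z^m$, define $\la_m(u)\in\Lambda_m^*$ by
$$\la_m(u)\big(\pi(w,z)\big)=u\cdot w .$$
This functional has norm at most $n^C|u|$. In Model II, $\Lambda_m$ is a direct sum along a fixed partition of the coordinates. Hence $\la_m(u)$ determines the values of $\la_m$ on the odd part and on the even part of $u$. If $m$ is not regular, we set $\Lambda_m=0$ and $\la_m=0$.

Suppose that a lattice $Z$ of rank at most $r$ is generated by at most $2r$ vectors of length at most $1$. Its covering radius in its span is at most $r$. Comparing volumes of Voronoi cells shows that
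\begin{equation}\label{count}
\text{a translate of $Z$ has at most $(2R+2r)^r/\covol(Z)$ points in a ball of radius $R$.}
\end{equation}
Since $\Lambda_m$ is primitive, this applies to $\Lambda_m^*$. So, given $\Lambda_m$, the functional $\la_m(u)$ of a vector with entries at most $n^T$ has at most $n^{Cr}\covol(\Lambda_m)\le e^{CnL}$ possible values.

For regular $m$ we have $1\le\covol(K_m)=\det(N_mN_m^{\mathsf T})^{1/2}\le e^{CnL}$. Put
$$\ell_m=\E\big[\mathbf 1_{m\text{ regular}}\log\covol(K_m)\big].$$
Suppose that $m-1$ is also regular. Adjoining the column $X_m$ to $N_{m-1}$ multiplies its Gram determinant by $1+X_m^{\mathsf T}(N_{m-1}N_{m-1}^{\mathsf T})^{-1}X_m\le n^C$. Adjoining the last row multiplies it by at most $n^C$. With Lemma \ref{lem:reg}, this gives
\begin{equation}\label{slow}
\ell_m-\ell_{m-1}\le CL .
\end{equation}

\subsection{Deleting an index}
The next lemma says that the last basis vector $e_m$ at size $m$ carries nearly all the information of the new column at size $m-1$. A prime symbol on a vector denotes deletion of its last coordinate.

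\begin{lemma}\label{lem:delete}
Suppose that $m-1$ and $m$ are regular, and that $u_1,\dots,u_k\in\Z^m$ have entries at most $n^T$. Given $U$, $\Lambda_m$, $\la_m(e_m)$ and the $\la_m(u_i)$, there are at most $n^{C(k+1)}$ possibilities for
$$\big(\Lambda_{m-1},\ \la_{m-1}(X_m),\ \la_{m-1}(u_1'),\dots,\la_{m-1}(u_k')\big).$$
\end{lemma}

\begin{proof}
Let $\omega$ be the $m$th row of $U$. Define
$$K^+=\{(w',a,z)\in\Z^{m-1}\times\Z\times\Z^r:A_{m-1}w'+aX_m+U_{m-1}z=0\},$$
$$\pi^+(w',a,z)=(z,\,U_{m-1}^{\mathsf T}w',\,a,\,X_m\cdot w').$$
This is the previous construction with $X_m$ as one more auxiliary column. So $\Lambda^+=\pi^+(K^+)$ is primitive of rank $r+1$, and $\pi^+$ distorts lengths by at most $n^C$. The non-degenerate quadratic form $(z,y,a,b)\mapsto z\cdot y+ab$ vanishes on $\Lambda^+$, because there it equals $-w'\cdot A_{m-1}w'=0$.

The sublattice $K_m\subset K^+$ is the kernel of $\rho=X_m\cdot w'-\omega\cdot z$. On $K_m$ we have
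$$\pi^+=(z,\ U_m^{\mathsf T}w-a\omega,\ a,\ \omega\cdot z),\qquad a=e_m\cdot w .$$
So the given data determine $W=\pi^+(K_m)$ and its identification with $\Lambda_m$. Over $\Q$, the quotient $W^\perp/W$ is a non-degenerate plane, which has at most two isotropic lines. Hence there are at most two possibilities for $\Lambda^+$.

Fix one of them, and choose $v\in\Lambda^+$ generating $\Lambda^+/W$. Surjectivity of $N_m$ gives $\rho(v)=\pm1$. By the second part of \eqref{regular}, some vector of $K^+\otimes\R$ of length at most $3n$ has the same value of $\rho$. Therefore $v$ is within $n^C$ of $W\otimes\R$.

The functional $f_i=u_i'\cdot w'$ on $\Lambda^+$ is integral and has norm at most $n^C$. Once the last coordinate of $u_i$ is specified, in at most $3n^T$ ways, $f_i$ is known on $W$. Then $f_i(v)$ is an integer in a known interval of length $n^C$. So there are at most $n^C$ possibilities for each $f_i$. Restricting $\Lambda^+$, its last coordinate and the $f_i$ to the hyperplane $a=0$ gives the required tuple.
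\end{proof}

\section{Treatment for large primes: growth of entropy}\label{sec:ent}

Let $u_1,u_2,\dots$ be vectors of i.i.d.\ copies of $\xi$, independent of each other and of $(A_n,U)$. We call them \emph{samples}, and truncate them to $\Z^m$ as needed. All entropies below are conditional on $U$. Define
$$B_m(k)=\big(\Lambda_m,\la_m(u_1),\dots,\la_m(u_k)\big),\qquad h_m(k)=\HH(B_m(k)),\qquad\iota_m(k)=h_m(k+1)-h_m(k).$$
The samples are exchangeable, so $\iota_m(k)$ is non-increasing in $k$. This section proves the following.

\begin{prop}\label{prop:ent}
For all $m\le n$ we have $\iota_m(0)=\HH(\la_m(u_1)\mid\Lambda_m)\ge\ell_m-C\Delta$.
\end{prop}

For $m\ge s$, let $\mathbf e\in\Z^m$ be the sum of the last $s$ basis vectors, and put
$$E=\la_m(\mathbf e),\qquad\kappa_m(k)=\HH(E\mid B_m(k))\le CnL .$$
In Model II, $E$ determines both $\la_m(e_{m-1})$ and $\la_m(e_m)$.

\begin{lemma}\label{lem:loop}
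For $s\le m\le n$ and $k\le n$,
$$\iota_m(k)-\kappa_m(k)\le h_m(k+1)-h_{m-s}(k+1)+C(k+1)L .$$
\end{lemma}

\begin{proof}
The claim is equivalent to $h_{m-s}(k+1)\le\HH(B_m(k),E)+C(k+1)L$.

In Model I, the column $X_m$ can serve as the $(k+1)$st sample at size $m-1$. On the event of Lemma \ref{lem:reg}, Lemma \ref{lem:delete} leaves at most $n^{C(k+1)}$ possibilities for $B_{m-1}(k+1)$ given $(B_m(k),E)$.

In Model II, apply Lemma \ref{lem:delete} twice. Include $e_{m-1}$ among the vectors the first time, and $X_m$ the second time. The vectors $X_{m-1}$ and $X_m'$ are supported on opposite sides, and their difference, with the appropriate sign, is a new sample at size $m-2$.

Finally, $B_{m-s}(k+1)$ takes at most $e^{Cn^2L}$ values. So the exceptional event contributes at most $\log2+Cn^{-8}L$ to the conditional entropy.
\end{proof}

\subsection{A weighted sum has full entropy}
Let $a_0=\lceil(T+2)\log_2n\rceil$ and $b_0=\lceil8(T+4)L/\al\rceil$. Let $\gamma_1\le\dots\le\gamma_t$ list the numbers $1,2,4,\dots,2^{a_0}$, each repeated $b_0$ times. Then $t\le CL^2/\al$, and each $\gamma_{i+1}$ is the sum of one or two earlier terms.

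Let $v_1,\dots,v_t\in\Z^m$ be independent of each other and of everything above. Their coordinates are independent. The first $m-s$ have the law of $\xi$, and the last $s$ have the law $\nu$ introduced before \eqref{psi}.

\begin{lemma}\label{lem:smooth}
Fix $(A_m,U)$ with $m$ regular. Then $\la_m(\sum_j\gamma_jv_j)$ takes no value with probability greater than $n^{Cr}/\covol(K_m)$.
\end{lemma}

\begin{proof}
The torus $\mathbb T=(K_m\otimes\R)/K_m$ has volume $\covol(K_m)$ and embeds in $(\R/\Z)^{m+r}$. Apply Fourier inversion on $\mathbb T$ and \eqref{psi}. Since multiplication by $d$ preserves Haar measure, it suffices to show that
$$\int_{\mathbb T}\exp\Big(-2\al\sum_{j\le t}\sum_{i\le m-s}\|\gamma_jw_i\|^2\Big)\le n^{Cr}.$$
Let $\eps=2^{-a_0}$ and $I=\{i\le m-s:\|w_i\|>\eps\}$. For each $i\in I$, some $0\le a\le a_0$ has $\|2^aw_i\|\ge1/4$. So the integrand is at most $e^{-\al b_0|I|/8}\le(\eps/n)^{|I|}$.

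To bound the volume of the set with a given $I$, lift its points to $y\in[-1/2,1/2)^{m+r}$. Then $N_my\in\Z^m$. Two lifts whose coordinates differ by at most $2\eps$ have the same image, since $4\eps n^{T+1}<1$. So at most $\eps^{-(|I|+s+r)}$ images occur. The lifts with a given image lie in an affine $r$-plane, which meets the cube in volume at most $n^{Cr}$.

The integral is thus at most $n^{Cr}\eps^{-(s+r)}\sum_In^{-|I|}$, and $\sum_In^{-|I|}\le(1+1/n)^n\le e$.
\end{proof}

\subsection{The sum-difference inequality}
Let $b_1=\lceil20L/\al^2\rceil$ and $t'=tb_1$, so that $t'\le CL^3/\al^3$.

\begin{lemma}\label{lem:gain}
For $s\le m\le n$ and $k\ge0$,
$$\ell_m-\iota_m(k)\le(t-1)\big(\iota_m(k)-\kappa_m(k)\big)+2t\big(\kappa_m(k)-\kappa_m(k+t')\big)+Ct^2L .$$
\end{lemma}

\begin{proof}
We drop the subscript $m$. Throughout this proof, $\HH$ is also conditional on $B(k)$. The functionals then lie in a fixed torsion-free group $\Lambda^*$, and $\HH(E)=\kappa(k)$. Put
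$$R_j=\la(v_j),\qquad Y_i=\sum_{j\le i}\gamma_jR_j .$$

\emph{Step 1.} We claim that, for every $S\subset\{1,\dots,t\}$,
\begin{equation}\label{hidden}
\HH\big(E\mid(R_j+\mathbf 1_{j\in S}\,dE)_{j\le t}\big)\ge\kappa^-:=\kappa(k+t')-CtL .
\end{equation}
The laws of $v_j$ and of $v_j+d\mathbf e$ have density at most $\al^{-2}$ with respect to the law of a sample. So we can generate $v_j+\mathbf 1_{j\in S}d\mathbf e$ by rejection sampling from a block of $b_1$ further samples, each accepted with probability $\al^2$.

Let $\mathcal I$ record the first accepted position in each block, or a failure. It has entropy at most $CtL$, and a failure has probability at most $tn^{-20}$. Given a successful value of $\mathcal I$, the accepted vectors have the required joint law and are independent of $(A_n,U,u_1,\dots,u_k)$. Their functionals are determined by $B(k+t')$ and $\mathcal I$. Hence $\kappa(k+t')$ is at most the left side of \eqref{hidden} plus $\HH(\mathcal I)+tn^{-20}\cdot CnL$. This proves the claim.

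\emph{Step 2.} Fix $1\le i<t$, write $\gamma=\gamma_{i+1}$, and consider the pairs
$$Z=\big(Y_i,\ \gamma(R_{i+1}+dE)\big),\qquad Z'=\big(Y_i+\gamma dE,\ \gamma R_{i+1}\big).$$
Both have coordinate sum $Y_{i+1}+\gamma dE$. Submodularity therefore gives
$$\HH(Y_{i+1}\mid E)\le\HH(Y_{i+1}+\gamma dE)\le\HH(Z)+\HH(Z')-\HH(Z,Z')=\HH(Z')-\HH(E\mid Z).$$
The equality holds because $(Z,Z')$ and $(Z,E)$ determine each other.

By \eqref{hidden} with $S=\{i+1\}$, we have $\HH(E\mid Z)\ge\kappa^-$. By \eqref{hidden} with $S\subset\{1,\dots,i\}$ chosen so that $\sum_{j\in S}\gamma_j=\gamma$, we have $\HH(E\mid Z')\ge\kappa^-$. Since $\HH(Z')=\HH(Z'\mid E)+\HH(E)-\HH(E\mid Z')$, we conclude that
\begin{equation}\label{step}
\HH(Y_{i+1}\mid E)\le\HH(Y_i\mid E)+\HH(R_1\mid E)+\kappa(k)-2\kappa^- .
\end{equation}

\emph{Step 3.} We may couple $v_1$ with $u_{k+1}$ so that they differ only in the last $s$ coordinates. Then $R_1$ is determined by $\la(u_{k+1})$, $E$ and that difference. Hence $\HH(R_1\mid E)\le\iota(k)+CL$. Summing \eqref{step}, and using $Y_1=R_1$, gives
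$$\HH(Y_t\mid E)\le\iota(k)+(t-1)\big(\iota(k)+\kappa(k)-2\kappa(k+t')\big)+Ct^2L .$$
On the other hand, conditioning further on $A_m$ and applying Lemma \ref{lem:smooth} gives $\HH(Y_t\mid E)\ge\ell_m-CrL$. Since $r\le Ct$ and $\kappa$ is non-increasing, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ent}}
Let $k_0=\lceil\sqrt{t'n}\,\rceil$, so that $t\le k_0\le n/2$. Define
$$\Sigma=\sum_{j=k_0+1}^{2k_0}j,\qquad\phi_m=\frac1\Sigma\sum_{j=k_0+1}^{2k_0}h_m(j),\qquad\mu_m=\frac1{k_0}\sum_{k=k_0}^{2k_0-1}\iota_m(k).$$
The function $h_m$ is concave and non-negative. So $j\mu_m\le h_m(j)\le h_m(0)+j\iota_m(0)$ for $k_0\le j\le2k_0$, and therefore
\begin{equation}\label{sandwich}
\mu_m\le\phi_m\le\iota_m(0)+h_m(0)/k_0 .
\end{equation}

Insert Lemma \ref{lem:loop} into Lemma \ref{lem:gain}, and average over $k_0\le k<2k_0$. The differences $\kappa_m(k)-\kappa_m(k+t')$ telescope to a sum of at most $Ct'nL\le Ck_0^2L$. With $\tau=(t-1)\Sigma/k_0\le2tk_0$, we obtain
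$$\ell_m-\phi_m\le\ell_m-\mu_m\le\tau(\phi_m-\phi_{m-s})+Ctk_0L .$$
Write $\delta_m=\ell_m-\phi_m$. By \eqref{slow}, this becomes
$$(1+\tau)\delta_m\le\tau\delta_{m-s}+Ctk_0L .$$
For $0\le m<s$ we have $\delta_m\le\ell_m\le CL$. Induction on $m$ now gives $\delta_m\le Ctk_0L\le C\Delta$ for all $m\le n$.

It remains to bound $h_m(0)$. The primitive lattice $\Lambda_m$ is determined by its rational span. By Cramer's rule, this span has a basis of $r$ vectors in $\Z^{2r}$ with entries at most $e^{CnL}$. So $h_m(0)/k_0\le Cr^2nL/k_0\le C\Delta$, and \eqref{sandwich} completes the proof. \qed

\section{Treatment for large primes: proof of Theorem \ref{thm:thin}}\label{sec:thin}

Let $Z_m\subset\Lambda_m^*$ be generated by the coordinate functionals $z_1,\dots,z_r$, and put $G_m=\Lambda_m^*/Z_m$. For regular $m$ we have $K_m^*=\Z^{m+r}/N_m^{\mathsf T}\Z^m$. Hence $\la_m$ induces an isomorphism $\cok(A_m)\simeq G_m$.

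Call $m$ \emph{good} if it is regular and $A_m$ has corank at most one over $\Q$. This property is determined by $\Lambda_m$. By Lemma \ref{lem:reg} and Proposition \ref{prop:mod}, with probability $1-o(1)$ every $m$ with $n/2<m\le n$ is good.

For good even $m$, the group $G_m$ is finite, and we put $H_m=1$. For good odd $m$, let $w_0$ be a primitive kernel vector of $A_m$. Then $v_0=\pi(w_0,0)$ generates $\Lambda_m\cap\{z=0\}$, and we put $H_m=|v_0|$. The map $f\mapsto f(v_0)$ identifies $G_m/G_{m,\tors}$ with $\Z$, and we call $f(v_0)$ the \emph{free part}. For even $m$ the free part is $0$. The class of a sample has free part at most $n^CH_m$ in absolute value.

\begin{lemma}\label{lem:avoid}
Let $y>0$, and let $\mathcal B\subset G_m$ be determined by $\Lambda_m$. Suppose that $\mathcal B$ is empty unless $m$ is good, and that $|\mathcal B|\le e^{-y}H_m|G_{m,\tors}|$ when $m$ is good. Then the class of $\la_m(u_1)$ lies in $\mathcal B$ with probability at most $C\Delta/y$.
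\end{lemma}

\begin{proof}
Let $m$ be good. The saturation of $Z_m$ in $\Lambda_m^*$ has covolume $H_m/\covol(\Lambda_m)$, and contains $Z_m$ with index $|G_{m,\tors}|$. Apply \eqref{count} to each coset in $\mathcal B$. It follows that at most $e^{-y}n^{Cr}\covol(\Lambda_m)$ possible values of $\la_m(u_1)$ have class in $\mathcal B$.

There are at most $n^{Cr}\covol(\Lambda_m)$ possible values in all, and $\covol(\Lambda_m)\le n^{Cr}\covol(K_m)$. If $\varrho$ denotes the probability in question, then
$$\iota_m(0)\le\log2+\ell_m+CrL-y\varrho .$$
Now apply Proposition \ref{prop:ent}.
\end{proof}

\begin{lemma}\label{lem:tight}
In both models, $\lim_{g_0\to\infty}\liminf_{n\to\infty}\P(1\le g\le g_0)=1$.
\end{lemma}

\begin{proof}
In Model II, $g$ is the order of the cokernel of an $(n/2-1)\times(n/2)$ i.i.d.\ matrix, whenever that cokernel is finite. By \cite[Theorem 1.1]{NW0} with $u=1$, this cokernel converges in law to a finite random group.

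In Model I, we have $g\mid\Pf(A_n)$. So Proposition \ref{prop:small} controls the valuations of $g$ at fixed primes, and \eqref{middle} handles the other primes up to $P$. It remains to exclude the primes $p>P$.

We work on the event of Lemma \ref{lem:reg}, and assume that every $m>n/2$ is good. If $p\mid g$, then $A_{n-1}$ has corank at least $3$ modulo $p$. Let $m=n-j$, with $j\ge2$, be the last index for which the corank modulo $p$ increases from $A_m$ to $A_{m+1}$. All later steps up to $A_{n-1}$ decrease it, so $A_m$ has corank at least $j$ modulo $p$. In particular $j\le r_0$. The group $G_{m,\tors}$ has $p$-rank at least $j-1$, and the class of $X_{m+1}$ lies in $pG_m$.

For fixed $j$, let $\mathcal B$ consist of the classes with free part at most $n^CH_m$ that lie in $pG_m$ for some $p>P$ at which $G_{m,\tors}$ has rank at least $j-1$. There are at most $CnL$ such primes, so
$$|\mathcal B|\le n^CP^{-(j-1)}H_m|G_{m,\tors}| .$$
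The column $X_{m+1}$ is distributed as a sample and is independent of $(A_m,U)$. Lemma \ref{lem:avoid} bounds the probability that its class lies in $\mathcal B$ by $C/((j-1)L^2)$. The sum over $j$ is $O(1/L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Fix $g_0$ and take $m=n-1$. When $m$ is good, \eqref{expand} gives $\Pf(A_n)=\pm g\,(X_n\cdot w_0)$. Given $(A_m,U)$, the integer $X_n\cdot w_0$ has the same law as $u_1\cdot w_0$, which is the free part of $\la_m(u_1)$. In Model II this holds because $w_0$ is supported on the odd indices.

Let $\mathcal B$ consist of the classes whose free part $a$ satisfies $|a|\le n^CH_m$ and $ba\in\mathcal E_n$ for some integer $b$ with $1\le|b|\le g_0$. Then
$$|\mathcal B|\le2g_0^2n^Ce^{-y_n}H_m|G_{m,\tors}|\le e^{-y_n/2}H_m|G_{m,\tors}|$$
for large $n$. By Lemma \ref{lem:avoid},
$$\P\big(\Pf(A_n)\in\mathcal E_n,\ g\le g_0\big)\le C\Delta/y_n+o(1)=o(1).$$
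Let $g_0\to\infty$ and apply Lemma \ref{lem:tight}. Model I gives the statement for Pfaffians, and Model II the statement for determinants.
\end{proof}

\section{Further remarks and directions}

We have not reached the range $\al\ge n^{-1+\eps}$ of \cite{NW0}. The exponent $1/8$ comes from the need for $\Delta$ to be smaller than $\al n$, so that the moderate and large ranges of primes overlap. It has not been optimized. However, the averaging in Section \ref{sec:ent} always loses at least $\sqrt n$, so a further idea seems necessary below $\al=n^{-1/2}$.

We have also not treated the symmetric and Laplacian models of \cite{NW}. There the determinant is quadratic in the last column, whereas Lemma \ref{lem:dom} and Section \ref{sec:thin} use the linearity in \eqref{expand}.

Finally, it would be interesting to know whether Theorem \ref{thm:thin} holds for permanents. The sum-difference step in Lemma \ref{lem:gain} uses only linearity in a row, but we know of no substitute for Lemma \ref{lem:delete}.

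\end{document}
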